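\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\Zop}{Z^{\mathrm{op}}}

\begin{document}

\title[The open TS/ST correspondence]{The Open Topological String/Spectral Theory Correspondence for Local $\mathbb P^1\times\mathbb P^1$}
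\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the formula for the solutions of the quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$ that was proposed by Mari\~no and Zakany and made explicit by Fran\c cois and Grassi. For every $\hbar>0$ we construct a Jost solution that is entire in the position and in the spectral parameter. We show that the spectrum is simple and that this solution produces all the eigenfunctions. For almost every $\hbar$, we show that the conjectured sum of open string partition functions converges at large radius and equals the Jost solution. The sum extends by continuity to the remaining values of $\hbar$. Our method adapts the scattering theory on a strip that Perry and Wu developed for the Intermediate Long Wave equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
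The quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$ is the difference equation
\begin{equation}\label{curve}
\lambda\psi(x+i\hbar)+\lambda\psi(x-i\hbar)+(2\cosh x+\kappa)\psi(x)=0,
\end{equation}
where $\hbar>0$, $\kappa\in\C$, and $\lambda=e^{\xi/2}$ with $\xi\in\R$. It is the Baxter equation of the two-particle relativistic Toda chain, and it is the eigenvalue equation of
\[
H=2\cosh x+\lambda(e^{\hbar D}+e^{-\hbar D}),\qquad D=-i\partial_x .
\]
The inverse of $H$ is trace class on $L^2(\R)$ (\cite{KM}, \cite{LST}), so $\Xi(\kappa)=\det(1+\kappa H^{-1})$ is entire.

The topological string/spectral theory (TS/ST) correspondence has two parts. The closed part, due to Grassi, Hatsuda and Mari\~no \cite{GHM}, is a formula for $\Xi$; see \cite{BGT} for its relation to $q$-Painlev\'e equations. The open part is a formula for the solutions of \eqref{curve}. A single open string wave function is singular in $x$. Mari\~no and Zakany \cite{MZ1,MZ2} proposed that the singularities disappear after summing over shifts of the closed modulus and over the two sheets of the curve. Fran\c cois and Grassi \cite{FG} found the explicit form of this sum for general $\hbar$. They conjectured that it is a well-defined solution of \eqref{curve}, that it is entire in $x$ for every $\kappa$, and that it is an eigenfunction of $H$ at the zeros of $\Xi$.

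These assertions are tested analytically and numerically in \cite{FG}, where the proof is left open. The closest constructions that we know are those of Kashaev and Sergeev \cite{KS}, who impose cancellation of poles to obtain eigenfunctions for complex $\hbar$, and of Sciarappa \cite{Sc}, who proposed eigenfunctions built from gauge theory. In the four-dimensional limit, where the potential is a polynomial, the predicted quantization conditions were derived in \cite{BGR}.

Our goal is to prove the conjecture. The approach comes from the work of Perry and Wu \cite{PW} on the Lax operator $e^D(D-u)e^D$ of the Intermediate Long Wave equation. They define that operator by a quadratic form on functions holomorphic in a strip, invert imaginary shifts with a periodized Cauchy kernel, and describe Jost solutions by residue conditions with norming constants. They also compute the derivative of the scattering coefficient by integrating a Wronskian around the strip. We use each of these devices.

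We now describe the conjectured formula in our normalization. (The operator of \cite{FG} is $\lambda^{-1}H$, and their mass parameter is $-\xi/4$.) Write $[z]=2\sinh(z/2)$. Let $t=2a$ be the K\"ahler parameter, and set
\[
m=\lambda^2,\quad g=\frac{4\pi^2}\hbar,\quad T=\frac{2\pi t}\hbar,\quad y=\frac{2\pi x}\hbar,\quad \tilde\lambda=e^{\pi\xi/\hbar},\quad \tilde m=\tilde\lambda^2 .
\]
For a pair of partitions $Y=(Y_+,Y_-)$, give the box $(j,k)\in Y_\sigma$ the position $\phi_\square=\sigma t/2+(j-1)\epsilon_1+(k-1)\epsilon_2$. Put $\mathsf W=e^{t/2}+e^{-t/2}$ and $\mathsf V=\sum_\square e^{\phi_\square}$, and let $*$ reverse the sign of all exponents. The $4|Y|$ tangent weights $w$ are defined by
\begin{equation}\label{weights}
\sum_we^w=\mathsf W\mathsf V^*+e^{\epsilon_1+\epsilon_2}\mathsf W^*\mathsf V-(1-e^{\epsilon_1})(1-e^{\epsilon_2})\mathsf V\mathsf V^* .
\end{equation}
Nekrasov's partition function is $Z(t,m;\epsilon_1,\epsilon_2)=\sum_Yz_Y$, with $z_Y=m^{|Y|}/\prod_w[w]$. The unrefined partition function with one outer brane is
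\begin{equation}\label{Zop}
\Zop(y,t,m;g)=\sum_Yz_Y\prod_{\square\in Y}\frac{1-e^{\phi_\square-ig/2-y}}{1-e^{\phi_\square+ig/2-y}},\qquad \epsilon_1=-\epsilon_2=ig .
\end{equation}
The Nekrasov--Shatashvili free energy is
\[
F=-\sum_{n\ge1}\frac{\cot(n\hbar/2)}{n^2}e^{-nt}+F_{\mathrm{inst}},\qquad F_{\mathrm{inst}}=i\lim_{\epsilon\to0}\epsilon\log Z(t,m;i\hbar,\epsilon),
\]
where the limit is taken order by order in $m$. With $\cE=t\partial_t+\xi\partial_\xi+\hbar\partial_\hbar$ acting term by term, let
\[
J_0(t)=\frac1{2\pi}\Big(\frac{t^3}{6\hbar}-\frac{\xi t^2}{4\hbar}+\frac{(g-\hbar)t}{12}+(\cE-1)F\Big)-\sum_{n\ge1}\frac{e^{-nT}}{2n\sin^2(ng/2)} .
\]
Up to a constant, $J_0+\log Z(T,\tilde m;ig,-ig)$ is the closed grand potential of \cite{GHM}.

As in \cite{MZ1}, the open Nekrasov--Shatashvili factor is the resummed WKB solution. Let $P(x)=2\cosh x+2\cosh a$. For irrational $\hbar/2\pi$ there are unique formal series $v=1+O(m)$ and $\kappa(t)=2\cosh a+O(m)$ such that
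\begin{equation}\label{veq}
P(x)v(x-i\hbar)+\frac{m\,v(x+i\hbar)}{P(x+i\hbar)}=(2\cosh x+\kappa(t))\,v(x),\qquad v(-\infty)=1,
\end{equation}
and the coefficients of $v$ are rational in $e^x$ (Lemma \ref{lem:v}). The function $\kappa(t)$ inverts the quantum mirror map, and $\kappa(t+2\pi i)=-\kappa(t)$. Let $\Phi$ be the quantum dilogarithm \eqref{Phi}, and let
\[
\chi_\pm(x)=\exp\Big(\pm\frac{i(x^2-\xi x)}{2\hbar}-\frac x2\Big).
\]
The full grand potential $J$ is given by
\[
e^{J(x,t)}=e^{J_0(t)+\pi x/\hbar}\,\chi_-(x)\,\Phi(x-a)\Phi(x+a)\,v(-x)\,\Zop(y,T,\tilde m;g),
\]
and the sum of Fran\c cois and Grassi is
\begin{equation}\label{Psi}
\Psi(x,t)=\sum_{N\ \mathrm{even}}e^{J(x,\,t+2\pi iN)}+e^{\frac{i\pi^2}{2\hbar}+\frac{\pi x}\hbar}\sum_{N\ \mathrm{odd}}e^{J(-x-i\pi,\,t+2\pi iN)} .
\end{equation}
We call $\hbar$ Diophantine if $\operatorname{dist}(n\hbar/2\pi,\Z)\ge cn^{-\tau}$ for some $c,\tau>0$ and all $n\ge1$. Almost every $\hbar$ is Diophantine.

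\begin{theorem}\label{main}
Fix $\xi\in\R$. For every $\hbar>0$ there is an entire function $\psi(x,\kappa)$ on $\C^2$, depending continuously on $\hbar$, with the following properties.
\begin{enumerate}[(i)]
\item $\psi(\cdot,\kappa)$ solves \eqref{curve} for every $\kappa\in\C$ (Proposition \ref{prop:psi}).
\item $\psi(\cdot,\kappa)$ lies in the domain of $H$ if and only if $\Xi(\kappa)=0$. The eigenvalues $E_n$ of $H$ are simple, and the functions $\psi(\cdot,-E_n)$ are nonzero and form an orthogonal basis of $L^2(\R)$ (Section \ref{sec:bound}).
\item If $\hbar$ is Diophantine, there are constants $t_0$ and $A$, depending on $\xi$ and $\hbar$, such that all the series above converge for $\real t>t_0$ and $\real x\ne\pm\real t/2$, and
\[
\psi(x,\kappa(t))=e^A\,\Psi(x,t)
\]
there (Sections \ref{sec:series} and \ref{sec:norm}).
\end{enumerate}
\end{theorem}

Thus $e^A\Psi$ continues to an entire function of $(x,\kappa)$, and then by continuity to all $\hbar>0$, and it has the three conjectured properties. Proposition \ref{prop:psi} also gives its expansion at $\kappa=0$.

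\begin{remark}
At rational $\hbar/2\pi$ the separate factors of $e^J$ have poles. At every non-Diophantine $\hbar$ we understand \eqref{Psi} as the limit of the whole sum, and we do not prove that this limit can be taken term by term. We also do not evaluate the normalizing constant $A$. The leading term of (iii) as $x\to+\infty$ is the determinant formula of \cite{GHM}. The continuation in $\kappa$ needs that formula, so we include a derivation in Section \ref{sec:norm}.
\end{remark}

\subsection{Notations and conventions}
The following symbols are used in several sections.

\medskip
\begin{tabular}{@{}l@{\qquad}l@{}}
$\cC_\eta$ & periodic Cauchy integral on $\R+i\eta$, \eqref{cauchy}\\
$s$, $\Gamma$ & double sine function \eqref{s} and free solution \eqref{Phi}\\
$\Lambda^\pm$, $\cB$ & sets of poles, and functions with such poles (Section \ref{sec:dense})\\
$\{f,h\}$ & the Casoratian $\lambda\big(f(x)h(x+i\hbar)-h(x)f(x+i\hbar)\big)$\\
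$\cN_\kappa$, $f_\pm$ & solution space and Jost pair (Definition \ref{def:jost})\\
$\va\wedge\vb$ & determinant of two row vectors in $\C^2$\\
$\mathsf e_{jk}$ & $2\times2$ matrix units\\
$f'$, $\dot f$ & derivatives in $x$ and in $a$
\end{tabular}
\medskip

Constants $C,c$ may depend on $\xi$ and $\hbar$.

\section{Function theory on the strip}

In this section, we collect the facts about imaginary shifts that are needed later.

\subsection{The periodic Cauchy integral and the domain of $H$}
Up to a scaling and an additive constant, the $\coth$ integral of \cite[Section 2]{PW} is
\begin{equation}\label{cauchy}
\cC_\eta h(x)=\frac1{i\hbar}\int_{\R+i\eta}\frac{h(z)\,dz}{1-e^{2\pi(x-z)/\hbar}} .
\end{equation}
It is $i\hbar$-periodic and holomorphic off the lines $\R+i\eta+i\hbar\Z$. Suppose that $h$ is smooth with compact support, or is holomorphic and exponentially decaying in a thin strip around the contour. Then $\cC_\eta h$ is bounded and tends to $0$ uniformly as $\real x\to+\infty$. By Plemelj's formula it has continuous boundary values, and the upper one minus the lower one is $h$.

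As in \cite{PW}, we define $H$ by a quadratic form, here
\[
q(\psi,\psi)=\int_\R2\cosh x\,|\psi|^2\,dx+\lambda\|e^{\hbar D/2}\psi\|^2+\lambda\|e^{-\hbar D/2}\psi\|^2 .
\]
This form is closed and positive. Its domain $Q$ consists of the functions in the Hardy space of $|\imag x|<\hbar/2$ such that $e^{|x|/2}\psi\in L^2(\R)$.

\begin{lemma}\label{lem:domain}
Let $\psi$ be holomorphic in $|\imag x|<\hbar$ and continuous on the closure. Suppose that for some $c>0$,
\[
|\psi(x)|\le C\exp\big(|\real x|\,(|\imag x|/\hbar-\tfrac12-c)\big).
\]
If $h=\lambda\psi(\cdot+i\hbar)+\lambda\psi(\cdot-i\hbar)+2\cosh x\,\psi$ is in $L^2(\R)$, then $\psi$ is in the domain of $H$ and $H\psi=h$.
\end{lemma}

\begin{proof}
The bound gives $\psi\in Q$. Gaussian mollification converges strongly on exponentially weighted $L^2$ spaces. Applying this in $x$ and in the Fourier variable, we see that the functions $\varphi=e^{-\epsilon x^2}e^{-\epsilon'D^2}\varphi_0$ with $\varphi_0\in Q$ are dense in $Q$. They are entire, with Gaussian decay on horizontal strips. Shifting contours by $\pm i\hbar/2$ gives $q(\varphi,\psi)=\langle\varphi,h\rangle$.
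\end{proof}

\subsection{The free solution}
Let $s$ be the reciprocal of the hyperbolic gamma function of \cite{Ru} with periods $\hbar$ and $2\pi$. It is meromorphic, its poles are the points $i\hbar(j+\frac12)+i\pi(2k+1)$ with $j,k\ge0$, and
\begin{equation}\label{s}
\frac{s(x-i\hbar/2)}{s(x+i\hbar/2)}=2\cosh\frac x2,\qquad \frac{s(x-i\pi)}{s(x+i\pi)}=2\cosh\frac y2,\qquad s(x)s(-x)=1 .
\end{equation}
The poles are simple if $\hbar/2\pi$ is irrational. With $\varrho(x)=\frac{x^2}{4\hbar}+\frac{\hbar+g}{48}$, the difference $\log s\mp i\varrho$ and its derivatives in $x$ and $\hbar$ decay exponentially as $\real x\to\pm\infty$, uniformly on horizontal strips. Define
\begin{equation}\label{Phi}
\Phi(x)=s(\tfrac{i\hbar}2-x)e^{i\varrho(\frac{i\hbar}2-x)},\qquad \Gamma(x)=e^{-\frac{i\xi x}{2\hbar}}\prod_\pm s(x\pm a+\tfrac{i\hbar}2).
\end{equation}
From \eqref{s} we obtain
\begin{gather}
\lambda\Gamma(x-i\hbar)=P(x)\Gamma(x),\qquad \Gamma(x)\Gamma(-x)=1/P(x),\label{G1}\\
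\frac{\Gamma(x+i\pi)}{\Gamma(x-i\pi)}=\beta(x):=\frac{-\tilde\lambda}{[y-T/2][y+T/2]},\qquad \frac{\Phi(x+i\pi)}{\Phi(x-i\pi)}=1-e^{-y},\label{G2}\\
\chi_-(x)\Phi(x-a)\Phi(x+a)=\varpi\,\Gamma(-x),\label{G3}
\end{gather}
where $\varpi\neq0$ does not depend on $x$. Hence $\varpi^{\mp1}\Gamma(\pm x)\sim\chi_\pm(x)$ as $x\to+\infty$. For large $|\real x|$ in a horizontal strip,
\begin{equation}\label{G4}
|\Gamma(x)|\asymp\exp\big(-|\real x|\,(\tfrac12+\imag x/\hbar)\big).
\end{equation}

\subsection{Functions with dense poles}\label{sec:dense}
Let $\hbar$ be Diophantine. Then so is $g$. Euler's identity $\sum_nz^n/\prod_{l=1}^n(1-q^l)=\exp\sum_nz^n/(n(1-q^n))$, with $q=e^{i\hbar}$ or $q=e^{ig}$, shows that
\begin{equation}\label{HL}
\prod_{l=1}^n|[il\hbar]|\ge C^{-n},\qquad \prod_{l=1}^n|[ilg]|\ge C^{-n}.
\end{equation}
For $\real x>0$ we have
\begin{equation}\label{logs}
\log s(x)=i\varrho(x)+\frac i2\sum_{n\ge1}\frac{(-1)^n}n\Big(\frac{e^{-nx}}{\sin(n\hbar/2)}+\frac{e^{-ny}}{\sin(ng/2)}\Big),
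\end{equation}
because the difference of the two sides has the periods $i\hbar$ and $2\pi i$ and vanishes at $+\infty$.

Let $\real a>0$, and let $\Lambda$ be the set of points
\[
p=\sigma a+i\pi(2k+1)+i\hbar j,\qquad \sigma=\pm,\quad j,k\in\Z .
\]
Let $\Lambda^+$ be the part with $k\ge0$, and let $\Lambda^-=-\Lambda^+$ be the rest. Put $\langle p\rangle=1+|j|+|k|$. The set $\Lambda$ is dense in two vertical lines, but
\begin{equation}\label{sep}
|p-p'|\ge c(\langle p\rangle\langle p'\rangle)^{-\tau}\quad(p\ne p'),
\end{equation}
and $|\imag p|\ge c\langle p\rangle^{-\tau}$ if $a$ is real. Let $\cB$ be the set of functions, defined off the two lines, which on every disc have the form
\begin{equation}\label{borel}
f=f_0+\sum_{p\in\Lambda}\sum_{n=1}^{n_0}\frac{f_{p,n}}{(x-p)^n},
\end{equation}
where $f_0$ is holomorphic and $f_{p,n}$ decays faster than every power of $\langle p\rangle$.

\begin{lemma}\label{lem:borel}
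$\cB$ is an algebra closed under differentiation. Each $f\in\cB$ has a formal Laurent series at each $p\in\Lambda$, compatible with these operations. Each Laurent coefficient grows at most polynomially in $\langle p\rangle$ for $p$ in a bounded set. If all polar parts vanish, $f$ is entire. For real $a$, the residue theorem holds on rectangles with horizontal sides in $\R+i\hbar\Z$ and vertical sides off the two lines.
\end{lemma}

\begin{proof}
By \eqref{sep}, the product of two terms of \eqref{borel} with $p\neq p'$ is a sum of partial fractions with coefficients bounded by a power of $\langle p\rangle\langle p'\rangle$. The rapid decay absorbs this loss. To multiply by a holomorphic function, subtract its Taylor polynomial at each $p$ in a slightly smaller disc.

Expanding \eqref{borel} term by term at $p$ gives the Laurent series and the bound on its coefficients. This series is the asymptotic expansion of $f$ as $x\to p$ horizontally, since then $|x-p'|\ge|p-p'|$ for $p'$ on the same line. It is therefore determined by $f$ and respects products. Finally, \eqref{borel} converges uniformly on the sides of the rectangle and can be integrated term by term.
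\end{proof}

In our applications the coefficients are holomorphic in $a$, with locally uniform bounds. Hence \eqref{borel} and the Laurent series can also be differentiated in $a$.

\section{Green's function and Jost solutions}\label{sec:jost}

In this section, we construct $\psi$ for arbitrary $\hbar>0$. The substitution $\psi=e^{\pm\pi x/\hbar}f$ turns \eqref{curve} into
\begin{equation}\label{flip}
\mathcal L_\kappa f:=(2\cosh x+\kappa)f-\lambda f(\cdot+i\hbar)-\lambda f(\cdot-i\hbar)=0 .
\end{equation}

\begin{definition}\label{def:jost}
$\cN_\kappa$ is the space of entire solutions of \eqref{flip} such that
\begin{equation}\label{bound}
|f(x)|\le C\exp\big(|\real x|\,(|\imag x|/\hbar-\tfrac12)\big)
\end{equation}
on every horizontal strip. A Jost pair consists of $f_\pm\in\cN_\kappa$ with $\{f_+,f_-\}=1$ and $f_\pm=\chi_\pm+o(e^{-x/2})$ as $x\to+\infty$ on $\R$.
\end{definition}

To show that $f\in\cN_\kappa$, it suffices that $f$ be holomorphic in $|\imag x|<\hbar$, continuous on the closure, and satisfy \eqref{bound} there and \eqref{flip} on $\R$. The equation then extends both $f$ and the bound.

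The Casoratian of two elements of $\cN_\kappa$ is $i\hbar$-periodic and bounded on $-\hbar\le\imag x\le0$, so it is constant. A Jost pair is therefore a basis of $\cN_\kappa$. When one exists, an element of $\cN_\kappa$ is determined by its asymptotics at $+\infty$. In particular, $f_+=\overline{f_-}$ on $\R$ if $\kappa$ is real.

\begin{lemma}\label{lem:exist}
A Jost pair exists for all sufficiently large $\kappa>0$, locally uniformly in $\hbar$. It depends continuously on $\hbar$, with locally uniform constants in \eqref{bound}.
\end{lemma}

\begin{proof}
In this proof only, choose $a>0$ with $\kappa=2\cosh a$. Put $r(x)=\Gamma(x)/\Gamma(-x)$ and fix $0<\eta<\min(\pi,\hbar/2)$. The asymptotics of $s$ give, for real $x$,
\[
|r(x+i\eta)|+|r(x-i\eta)|^{-1}\le Ce^{-\eta(|x-a|+|x+a|)/\hbar}.
\]
The $L^1$ norm of the right side tends to $0$ as $a\to\infty$. For large $a$, the system
\[
\va=(\varpi^{-1},0)-\cC_{-\eta}(\vb/r),\qquad \vb=(0,\varpi)+\cC_\eta(r\va)
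\]
is thus solved by a Neumann series for $\va\in L^\infty(\R+i\eta)$ and $\vb\in L^\infty(\R-i\eta)$. Define
\[
f=(f_+,f_-)=\begin{cases}\Gamma(-x)\vb,&\eta<\imag x<\hbar+\eta,\\ \Gamma(x)\va+\Gamma(-x)\vb,&|\imag x|<\eta,\\ \Gamma(x)\va,&-\hbar-\eta<\imag x<-\eta.\end{cases}
\]
The jumps of $\va$ and $\vb$ make $f$ continuous. Since $\Gamma$ has no poles in $\imag x<\pi$, $f$ is holomorphic. For real $x$, periodicity and \eqref{G1} give $\lambda f(x-i\hbar)=P\Gamma(x)\va$ and $\lambda f(x+i\hbar)=P\Gamma(-x)\vb$. Their sum is \eqref{flip}, and $\{f_+,f_-\}=\va\wedge\vb\to1$ as $x\to+\infty$. The remaining claims follow from \eqref{G3}, \eqref{G4} and the uniform convergence of the Neumann series.
\end{proof}

The next formula is of the type used by Takhtajan and Faddeev \cite{FT}.

\begin{lemma}\label{lem:green}
Let $\kappa\ge0$, and let $f=(f_1,f_2)$ with $f_j\in\cN_\kappa$ and $\{f_1,f_2\}=1$. Then $(H+\kappa)^{-1}$ has the kernel
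\[
G(x,z)=\frac{f(x)\wedge f(z)}{2i\hbar\sinh(\pi(x-z)/\hbar)},
\]
and
\begin{equation}\label{trace}
\partial_\kappa\log\Xi=\frac1{2\pi i}\int_\R f'\wedge f\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The operator with kernel $\hat G(x,z)=e^{-\pi(x-z)/\hbar}G(x,z)$ is
\begin{equation}\label{Ghat}
\hat Gh=f_2\,\cC_0(f_1h)-f_1\,\cC_0(f_2h).
\end{equation}
This function is holomorphic in $|\imag x|<\hbar$. Its values on $\R+i\hbar$ involve the lower boundary values of $\cC_0$, and its values on $\R-i\hbar$ involve the upper ones. Hence
\begin{equation}\label{inverse}
\mathcal L_\kappa\hat Gh=\{f_1,f_2\}h=h .
\end{equation}
For $h\in C_0^\infty(\R)$, Lemma \ref{lem:domain} applies to $Gh$ with $c=\pi/\hbar$ and gives $(H+\kappa)Gh=h$. Cauchy's estimate on discs of radius $(1+|x|)^{-1}$ bounds $f'$, and we obtain
\begin{equation}\label{Gbound}
|G(x,z)|\le C(1+|x|)e^{-(|x|+|z|)/2}e^{-\pi|x-z|/\hbar},\qquad x,z\in\R .
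\end{equation}
The resolvent is positive with a continuous kernel, so its trace is $\int G(x,x)\,dx$.
\end{proof}

Fix $\kappa_0\ge0$ at which there is a Jost pair $f^0_\pm$. Until the end of Section \ref{sec:bound}, $G$ and $\hat G$ refer to $\kappa_0$.

\begin{lemma}\label{lem:LS}
Let $h$ be bounded and continuous on $\R$, with
\[
h+(\kappa-\kappa_0)\hat Gh=\alpha_+f^0_++\alpha_-f^0_- .
\]
Then $h\in\cN_\kappa$, and $h=\alpha_+\chi_++\alpha_-\chi_-+o(e^{-x/2})$ as $x\to+\infty$. For two such functions, $\{h,\tilde h\}=\alpha_+\tilde\alpha_--\alpha_-\tilde\alpha_+$.
\end{lemma}

\begin{proof}
For $|\imag x|\le\hbar/8$ the kernel $\hat G(x,z)$ is holomorphic in $x$ and bounded by $Ce^{-|z|/2}$. So $h$ extends to a bounded holomorphic function there, and the properties of $\cC_0$ apply to $f^0_\pm h$. By \eqref{Ghat}, on $0<|\imag x|<\hbar$ the function $h$ is a combination of $f^0_\pm$ whose coefficients are bounded, are $i\hbar$-periodic, and tend to $\alpha_\pm$ at $+\infty$. This gives \eqref{bound} and the asymptotics, and \eqref{inverse} gives \eqref{flip}. The Casoratian is computed by letting $\real x\to+\infty$ on $\imag x=-\hbar/2$.
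\end{proof}

Put $\psi_0=e^{\pi x/\hbar}f_-^0$. Following the use of Fredholm minors in \cite{TW} and \cite{MZ1}, define
\begin{equation}\label{fredholm}
\psi(x_0,\kappa)=\Xi(\kappa_0)\sum_{n\ge0}\frac{(\kappa-\kappa_0)^n}{n!}\int_{\R^n}\det\big(\psi_0(x_j)\,\big|\,G(x_j,x_k)\big)_{\substack{0\le j\le n\\1\le k\le n}}\,dx_1\cdots dx_n .
\end{equation}

\begin{proposition}\label{prop:psi}
The function $\psi$ is entire in $(x,\kappa)$, is continuous in $\hbar$, and solves \eqref{curve}. If $\Xi(\kappa)\ne0$, a Jost pair exists at $\kappa$ and
\begin{equation}\label{psijost}
\psi(x,\kappa)=\Xi(\kappa)\,e^{\pi x/\hbar}f_-(x,\kappa).
\end{equation}
In particular, $\psi$ does not depend on $\kappa_0$, and \eqref{fredholm} also holds with $\kappa_0=0$.
\end{proposition}

\begin{proof}
Rescaling rows and columns shows that $e^{-\pi x/\hbar}\psi$ is the same series with $f^0_-$ and $\hat G$ in place of $\psi_0$ and $G$. By \eqref{Gbound} and Hadamard's inequality, that series converges uniformly on $\R$, locally uniformly in $\kappa$ and $\hbar$. The Fredholm series of $\det(1+(\kappa-\kappa_0)G)$ equals $\Xi(\kappa)/\Xi(\kappa_0)$. Expansion along the first row therefore gives
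\begin{equation}\label{LS}
\psi+(\kappa-\kappa_0)G\psi=\Xi(\kappa)\psi_0 .
\end{equation}
By Lemma \ref{lem:LS}, $e^{-\pi x/\hbar}\psi\in\cN_\kappa$, with locally uniform bounds. Since $\Xi(0)=1$, the Fredholm series also shows that $\Xi(\kappa_0)$ is continuous in $\hbar$. Vitali's theorem now gives joint analyticity and continuity in $\hbar$. Repeating the construction with $f^0_+$ and dividing by $\Xi(\kappa)$, we obtain a Jost pair from Lemma \ref{lem:LS}.
\end{proof}

\section{The bound states}\label{sec:bound}

In this section, we prove Theorem \ref{main} (ii). Let $E$ be an eigenvalue of $H$, and put $\mu=E+\kappa_0$.

\begin{lemma}\label{lem:decay}
If $\varphi=\mu G\varphi$ and $\varphi=O(e^{\pi|x|/\hbar})$ on $\R$, then $\varphi=O(e^{-(\pi/\hbar+1/3)|x|})$ and $H\varphi=E\varphi$.
\end{lemma}

\begin{proof}
By \eqref{Gbound}, a bound $O(e^{c|x|})$ with $|c|\le\pi/\hbar$ improves to $O(e^{(c-1/3)|x|})$. Iterate.
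\end{proof}

Every eigenfunction is bounded by \eqref{Gbound}, so the lemma applies to it.

\begin{lemma}\label{lem:simple}
The eigenvalue $E$ is simple, and a real eigenfunction $\varphi\neq0$ satisfies $b(\varphi):=\int_\R\psi_0\varphi\,dx\ne0$.
\end{lemma}

\begin{proof}
Let $h_\pm=e^{\pm\pi x/\hbar}\varphi$ and $b=b(\varphi)$. These functions are bounded, and $\varphi=\mu G\varphi$ gives
\begin{equation}\label{hpm}
h_--\mu\hat Gh_-=0,\qquad h_+-\mu\hat Gh_+=\frac\mu{i\hbar}\big(bf^0_+-\bar bf^0_-\big).
\end{equation}
By Lemma \ref{lem:LS}, $h_\pm\in\cN_{-E}$.

Suppose $b=0$. By \eqref{hpm} and Lemma \ref{lem:decay}, $e^{\pi x/\hbar}h_+$ is again a real eigenfunction. Both functions $e^{\pm2\pi x/\hbar}h_+$ then lie in $\cN_{-E}$. Hence $h(x)=h_+(x+i\pi)$ satisfies the bound of Lemma \ref{lem:domain} with $c=\pi/\hbar$. Since $\cosh(x+i\pi)=-\cosh x$, we get $Hh=-Eh$. This contradicts the positivity of $H$.

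If $\tilde\varphi$ is a second real eigenfunction, then $\{h_+,\tilde h_+\}=e^{4\pi x/\hbar}\{h_-,\tilde h_-\}=0$ by \eqref{hpm} and Lemma \ref{lem:LS}. The same lemma then shows that $b(\varphi)$ and $b(\tilde\varphi)$ are linearly dependent over $\R$. By the previous paragraph, so are $\varphi$ and $\tilde\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
If $\Xi(\kappa)\ne0$, then $e^{x/2}\psi\notin L^2$ by \eqref{psijost}, so $\psi\notin Q$. If $\kappa=-E$, then $H\psi=E\psi$ by \eqref{LS} and Lemma \ref{lem:decay}. Integrating \eqref{LS} against $\varphi$ gives $(\kappa+E)\int\varphi\psi\,dx=\mu\,\Xi(\kappa)b(\varphi)$. Hence
\[
\int_\R\varphi(x)\psi(x,-E)\,dx=\mu\,b(\varphi)\,\partial_\kappa\Xi(-E),
\]
which is nonzero by Lemma \ref{lem:simple}. Completeness follows from the spectral theorem.
\end{proof}

\section{A discrete Riemann--Hilbert problem}\label{sec:discrete}

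In this section, we solve a problem given by residue conditions on two arithmetic progressions, and expand the solution over partitions. Expansions of this kind for tau functions go back to \cite{NO} and \cite{GL}. We will use the results for two choices of parameters. So here $T,g,L,S$ are independent, with $\real T>0$, $g/2\pi$ irrational, and $LS\ne0$.

For $\alpha=(\sigma,k)\in I=\{\pm\}\times\{0,1,\dots\}$, set
\begin{equation}\label{b}
y_\alpha=\frac{\sigma T}2+ig(k+\tfrac12),\qquad b_\alpha=\frac{-\sigma S^\sigma L^{2k+1}}{[T]\prod_{l=1}^k[ilg]^2[\sigma T+ilg]^2}.
\end{equation}
For finite sets $A,B\subset I$, let $d_A=\prod[y_\alpha-y_{\alpha'}]^2$, taken over unordered pairs in $A$, and
\[
\Pi_{A,B}=\frac{(-1)^{|A|}d_Ad_B\prod_Ab_\alpha\prod_Bb_\alpha}{\prod_{\alpha\in A,\alpha'\in B}[y_\alpha+y_{\alpha'}]^2},\qquad O_{A,B}(y)=\frac{\prod_B(1-e^{-y_\alpha-y})}{\prod_A(1-e^{y_\alpha-y})}.
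\]
For $\nu=0,1$ define
\[
\Theta_\nu(y)=\sum_{|A|=|B|+\nu}\Pi_{A,B}\,O_{A,B}(y),\qquad \cT=\sum_{|A|=|B|}\Pi_{A,B}.
\]
By Cauchy's determinant formula and the Cauchy--Binet formula,
\begin{equation}\label{detK}
\cT=\det(1-K^2),\qquad K_{\alpha\alpha'}=\frac{\sqrt{b_\alpha}\sqrt{b_{\alpha'}}}{[y_\alpha+y_{\alpha'}]}.
\end{equation}

Suppose that $g$ is Diophantine and $\real T$ is large in terms of $L$. By \eqref{HL}, $|b_\alpha|\le|S|^\sigma\rho^{2k+1}$ with $\rho=C|L|e^{-\real T/2}<1$. The remaining factor of $\Pi_{A,B}$ is the square of a Cauchy determinant, bordered by one column if $\nu=1$. It is at most $(|A|!)^2$ times a factor $C_T(1+k)^{2\tau}$ for each element of $A$ and of $B$. Also, $\sum_A(2k+1)\ge|A|^2/2$. Hence all three sums converge absolutely and locally uniformly in $(S,T,y)$, provided $\real y\ne\pm\real T/2$.

\begin{lemma}\label{lem:res}
If $I$ is replaced by a finite subset, then
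\[
\Res_{y=y_\alpha}\Theta_\nu=-b_\alpha\,\Theta_{1-\nu}(-y_\alpha).
\]
\end{lemma}

\begin{proof}
Let $\alpha\notin A$ and $R=\prod_{B}[y_\alpha+y_{\alpha'}]/\prod_{A}[y_\alpha-y_{\alpha'}]$. Then
\[
\Pi_{A\cup\{\alpha\},B}=-b_\alpha R^{-2}\Pi_{A,B},\qquad \Pi_{B,A}O_{B,A}(-y_\alpha)=R^{-2}\Pi_{A,B}O_{A,B}(y_\alpha).
\]
So the term $(A\cup\{\alpha\},B)$ has residue $-b_\alpha\Pi_{B,A}O_{B,A}(-y_\alpha)$. Now sum, and note that $O_{B,A}(-y_\alpha)=0$ when $\alpha\in A$.
\end{proof}

For $N\in\Z$, with $\pm$ denoting the sign of $N$, put
\[
\ell_N(T,g)=[T]^{|N|}\prod_{l=1}^{|N|-1}[T\pm ilg]^{2(|N|-l)} .
\]
With $q=e^{ig}$, these exponents are generated by
\begin{equation}\label{fejer}
\frac{q^N-1-\frac N2(q-q^{-1})}{[ig]^2}=\frac{|N|}2+\sum_{l=1}^{|N|-1}(|N|-l)q^{\pm l}.
\end{equation}

\begin{lemma}\label{lem:part}
The pairs $(A,B)$ with $|A|=|B|+\nu$ are in bijection with the pairs $(N,Y)$ with $N\equiv\nu\bmod2$, in such a way that
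\[
\Pi_{A,B}=(-1)^{(N-\nu)/2}S^NL^{(N^2+\nu)/2}\,\frac{z_Y(T+iNg,L^2;ig,-ig)}{\ell_N(T,g)} .
\]
Moreover, $O_{A,B}(y)$ is the product over boxes in \eqref{Zop}, evaluated at $(y-i\nu g/2,\,T+iNg)$, times
\begin{equation}\label{vac}
\prod_{\sigma=\pm}\prod_{k=0}^{n_\sigma-1}\big(1-e^{\sigma T/2+ig(k+\frac12)-y}\big)^{-1},\qquad n_\sigma=\frac{\nu+\sigma N}2 .
\end{equation}
Here $\prod_{k=0}^{n-1}$ means $1/\prod_{k=n}^{-1}$ if $n<0$.
\end{lemma}

\begin{proof}
Let $A_\sigma$ and $B_\sigma$ be the parts of $A$ and $B$ with sign $\sigma$. Regard $A_\sigma$ as the particles and $B_{-\sigma}$ as the holes of a Maya diagram. This diagram is determined by its charge $n_\sigma=|A_\sigma|-|B_{-\sigma}|$ and a partition $Y_\sigma$. Put $N=n_+-n_-$ and $\Delta=\sum_Ae^{y_\alpha}-\sum_Be^{-y_\alpha}$.

We treat $e^{T/2}$ and $q^{1/2}$ as independent variables. Let $\mathsf W=e^{T/2}+e^{-T/2}$. Let $\mathsf W_1$ and $\mathsf V_1$ be $q^{\nu/2}$ times the characters in \eqref{weights}, taken at $t=T+iNg$ and $\epsilon_1=-\epsilon_2=ig$. Adding a box moves one occupied site up by one step. By induction on $|Y|$,
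\begin{equation}\label{maya}
\mathsf S:=\mathsf W+[ig]\Delta=\mathsf W_1+[ig]^2\mathsf V_1,\qquad \Big(\sum_A+\sum_B\Big)(2k+1)=\frac{N^2+\nu}2+2|Y| .
\end{equation}
The function $O_{A,B}$ depends multiplicatively on $\Delta=(\mathsf W_1-\mathsf W)/[ig]+[ig]\mathsf V_1$. The first summand gives \eqref{vac}, and the second gives the product over boxes.

To a character $\mathsf X=\sum n_w(e^w+e^{-w})$, with $n_w$ integral except possibly for $n_T\in\frac12\Z$, associate $\mathsf P(\mathsf X)=\prod[w]^{-2n_w}$. Set
\[
\mathsf U=\sum_Ae^{\sigma T/2}(\tfrac12+q+\dots+q^k)+\sum_Be^{-\sigma T/2}(\tfrac12+q^{-1}+\dots+q^{-k}).
\]
The character $\mathsf X=\mathsf W(\mathsf U+\mathsf U^*)-\Delta\Delta^*$ has no constant term. By \eqref{b} and \eqref{maya},
\[
\Pi_{A,B}=(-1)^{n_-}S^NL^{(N^2+\nu)/2+2|Y|}\,\mathsf P(\mathsf X).
\]
Since $[ig]\mathsf U=\Delta-\frac12(q^{1/2}+q^{-1/2})\sum_\sigma n_\sigma e^{\sigma T/2}$, we find
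\[
[ig]^2\mathsf X=\mathsf S\mathsf S^*-\mathsf W^2-\tfrac N2(q-q^{-1})(e^T-e^{-T}).
\]
The character \eqref{weights} equals $(\mathsf S\mathsf S^*-\mathsf W_1\mathsf W_1^*)/[ig]^2$. It consists of $2|Y|$ pairs $\pm w$, so $\mathsf P$ maps it to $1/\prod_w[w]$. It differs from $\mathsf X$ by $e^T$ times \eqref{fejer}, plus the image of that term under $*$. This difference contributes $1/\ell_N$.
\end{proof}

\section{Series for the Jost solutions}\label{sec:series}

In this section, we show that $\Psi$ is a multiple of the Jost solution. From now on $\hbar$ is Diophantine, although identities of formal series in $m$ need only that $\hbar/2\pi$ be irrational. The factorization of a solution as $\Gamma v$ is modeled on the treatment of the Toda chain in \cite{PG} and \cite{KT}.

\subsection{The resummed WKB solution}
Let $x_{\sigma j}=\sigma a+i\pi-i\hbar j$. Then $P'(x_{\sigma0})=-\sigma[t]$ and $P(x_{\sigma j})=[ij\hbar][\sigma t-ij\hbar]$. For $j\ge1$ put
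\[
\gamma_{\sigma j}=\frac{m^j}{P'(x_{\sigma0})P(x_{\sigma j})\prod_{l=1}^{j-1}P(x_{\sigma l})^2}.
\]

\begin{lemma}\label{lem:v}
Equation \eqref{veq} has a unique formal solution. It satisfies
\begin{equation}\label{vsys}
v(x)=1+\sum_{\sigma=\pm}\sum_{j\ge1}\frac{\zeta^\sigma\gamma_{\sigma j}\,v(-x_{\sigma j})}{1-e^{x_{\sigma j}-x}},\qquad \zeta=\frac{v(x_{+0})}{v(x_{-0})}.
\end{equation}
For $\real t$ large, the series $v$, $\kappa$, $\log\zeta$ and $\cE\log\zeta$ converge, $v\in\cB$, $\zeta=1+O(e^{-t})$, and $\kappa\sim e^a$. If $t$ is real, so is $\kappa$.
\end{lemma}

\begin{proof}
At the first order where two solutions differ, the differences satisfy $v_n(x-i\hbar)-v_n(x)=\kappa_n/P(x)$. Summing residues over $x_{+0}+i\hbar\Z$ gives $\kappa_n=0$. Then $v_n$ has two incommensurate periods and vanishes at $-\infty$, so it is zero. This proves uniqueness. For real $t$, the pair $(\overline{v(-\bar x)},\bar\kappa)$ is also a solution, so $\kappa$ is real.

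For existence, define $v$ recursively by \eqref{vsys}. Let $Rv$ be the left side of \eqref{veq} minus $2\cosh x\,v$. Its coefficients are rational in $e^x$ and bounded at $\pm\infty$. Their poles are simple and lie at the points $x_{\sigma j}$ with $j\ge1$, modulo $2\pi i$. We have
\[
\gamma_{\sigma,j+1}P(x_{\sigma j})P(x_{\sigma,j+1})=m\gamma_{\sigma j},\qquad v(x_{\sigma0})=\zeta^\sigma v(-x_{\sigma0}).
\]
These give $\Res_{x_{\sigma j}}Rv=\zeta^\sigma\gamma_{\sigma j}(Rv)(-x_{\sigma j})$, the second identity being used for $j=1$. So $Rv$ solves the linear equation in \eqref{vsys} with another constant in place of $1$. Calling this constant $\kappa$, we get $Rv=\kappa v$.

By \eqref{HL}, $|\gamma_{\sigma j}|\le(C|m|e^{-\real t})^j$. Evaluate \eqref{vsys} at $-x_{\sigma'j'}$ with $j'\ge0$. The denominators are at least $c(j+j')^{-\tau}$ in modulus. If $|m|e^{-\real t}$ is small, the resulting system is a contraction on the ball
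\[
\sup_{\sigma,\,j\ge0}\,(1+j)^{-\tau}|v(-x_{\sigma j})-1|\le\tfrac12 ,
\]
and it is holomorphic in $m$ and $t$. This gives the claims about $v$, $\zeta$ and $\kappa=(Rv)(0)/v(0)$. It also bounds the coefficient of $m^n$ in $\log\zeta$ by $(Ce^{-\real t})^n$.

That coefficient involves only the indices $j\le n$. For the system truncated in this way, the estimates persist for complex $\hbar$ within distance $cn^{-\tau-1}$ of the given value, because each divisor changes by a factor of at most $2$. Cauchy's estimate then gives the convergence of $\cE\log\zeta$.
\end{proof}

By uniqueness, $v$ is invariant under $(x,t)\mapsto(x+i\pi,t+2\pi i)$, and $\kappa$ changes sign.

To identify $\zeta$, we use two results of Nakajima and Yoshioka \cite{NY}. Their relevance to quantization conditions was observed by Grassi and Gu \cite{GG}. First, each coefficient of $\epsilon_1\epsilon_2\log Z$ is regular at $\epsilon_1=\epsilon_2=0$, so $\log Z$ has at most a simple pole along $\epsilon_2=0$. Second, \cite[Theorem 2.4]{NY} with $r=2$ and $k=d=1$ states that
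\begin{equation}\label{blowup}
\sum_{N\ \mathrm{odd}}\frac{(-1)^{\frac{N-1}2}m^{\frac{N^2-1}4}}{\hat\ell_N}\,Z(t+N\epsilon_1,m;\epsilon_1,\epsilon_2-\epsilon_1)\,Z(t+N\epsilon_2,m;\epsilon_1-\epsilon_2,\epsilon_2)=0 .
\end{equation}
Here, with $j,k\ge0$ and $\pm$ denoting the sign of $N$,
\[
\hat\ell_N=\prod_{j+k<|N|}[t\pm(j\epsilon_1+k\epsilon_2)]\prod_{j+k<|N|-1}[t\pm((j+1)\epsilon_1+(k+1)\epsilon_2)] .
\]

\begin{lemma}\label{lem:zeta}
We have $\log\zeta=i\partial_tF_{\mathrm{inst}}$. In particular, $J_0$ converges for large $\real t$.
\end{lemma}

\begin{proof}
Set $\epsilon_1=i\hbar$ in \eqref{blowup}, divide by $Z(t,m;\epsilon_1-\epsilon_2,\epsilon_2)$, and let $\epsilon_2\to0$. We find that $z=e^{i\partial_tF_{\mathrm{inst}}}$ solves
\begin{equation}\label{vanish}
\sum_{N\ \mathrm{odd}}(-1)^{\frac{N-1}2}m^{\frac{N^2-1}4}z^{-N}\,\frac{Z(t+iN\hbar,m;i\hbar,-i\hbar)}{\ell_N(t,\hbar)}=0 .
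\end{equation}
At $m=0$ this reads $z^{-1}-z=0$, so there is only one solution in $1+m\C[[m]]$. We show that $\zeta$ is a solution.

Apply Section \ref{sec:discrete} with $(t+i\hbar,\hbar,\lambda)$ in place of $(T,g,L)$, and with $S=-\lambda/(\zeta[t][t+i\hbar])$. Then
\[
b_{-0}=-\zeta[t],\qquad b_{+0}=\frac m{\zeta[t][t+i\hbar]^2},\qquad \frac{b_{\sigma k}}{b_{\sigma,k-1}}=\frac m{[ik\hbar]^2[\sigma(t+i\hbar)+ik\hbar]^2}.
\]
The function $w(x)=v(x+i\pi)/[x-a]$ is $2\pi i$-antiperiodic and vanishes at $\pm\infty$. Its poles are the points $-y_\alpha$, namely $a-ik\hbar$ and $-a-i(k+1)\hbar$. By \eqref{vsys} and the values just displayed, its residues are $b_\alpha w(y_\alpha)$. Hence
\[
w(x)=\sum_\alpha\frac{b_\alpha w(y_\alpha)}{[x+y_\alpha]} .
\]
Modulo any power of $m$, evaluation at the points $y_\alpha$ gives a finite homogeneous linear system, and the component $w(y_{-0})$ of its solution is a unit. So its determinant $\det(1-K)$ vanishes, and $\cT=0$. Expand $\cT$ by Lemma \ref{lem:part}, and use
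\[
([t][t+i\hbar])^N\ell_N(t+i\hbar,\hbar)=\ell_{N+1}(t,\hbar)/[t].
\]
The result is \eqref{vanish} with $z=\zeta$.

The coefficients of $F_{\mathrm{inst}}$ vanish at $t=+\infty$. The convergence of $J_0$ follows by integrating the bounds of Lemma \ref{lem:v} in $t$.
\end{proof}

\subsection{Norming constants}
By \eqref{G1} and \eqref{veq}, the functions $\Gamma(\pm x)v(\pm x)$ solve \eqref{flip} with $\kappa=\kappa(t)$. Their Casoratian is
\[
v(x)v(-x-i\hbar)-\frac{m\,v(-x)v(x+i\hbar)}{P(x)P(x+i\hbar)} .
\]
Its coefficients are rational in $e^x$ and $i\hbar$-periodic, so it equals the constant $v(+\infty)$. We set
\[
u_\pm(x)=\Gamma(\pm x)v(\pm x)/\sqrt{v(+\infty)},
\]
so that $\{u_+,u_-\}=1$. In the labeling of $\Lambda$, the function $\Gamma$ has poles for $j,k\ge0$ and zeros for $j,k<0$, while $v$ has poles for $j<0$. So $u_\pm$ has at most simple poles on $\Lambda^\pm$ and none on $\Lambda^\mp$. Define
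\[
\theta(t)=\frac{t^2-\xi t}{2\hbar}-\frac{\hbar+g}{12}+\partial_tF+\sum_{n\ge1}\frac{\cot(ng/2)}ne^{-nT}.
\]
From now on we use Section \ref{sec:discrete} with $T$ and $g$ as in the introduction, $L=\tilde\lambda$, and $S=ie^{i\theta}$. We write
\[
\delta_\alpha=\frac\hbar{2\pi}y_\alpha=\sigma a+i\pi(2k+1),\qquad c_\alpha=\frac\hbar{2\pi}b_\alpha .
\]

\begin{lemma}\label{lem:norming}
For every $p\in\delta_\alpha+i\hbar\Z$ we have $\Res_pu_+=c_\alpha u_-(p)$.
\end{lemma}

\begin{proof}
By \eqref{G1} and \eqref{vsys}, the relation holds at $p=\delta_\alpha$ and $p=\delta_\alpha-i\hbar$ with the constant
\[
\tilde c_\alpha=\frac{-\sigma\zeta^\sigma}{[t]\,\Gamma(-\delta_\alpha)^2}.
\]
Both sides satisfy the three-term recurrence given by \eqref{flip}, so it holds for all $p$. By \eqref{G2}, $\tilde c_{\sigma,k+1}/\tilde c_{\sigma k}=\beta(\delta_{\sigma k}+i\pi)^2$, which agrees with \eqref{b}.

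It remains to treat $k=0$. Let $d=i\hbar/2-i\pi$. From \eqref{s} we get $s(d+x)s(d-x)=[y]/[x]$. Hence
\[
\Gamma(-\delta_{+0})\Gamma(-\delta_{-0})=\frac{2\pi[T]}{\hbar\tilde\lambda[t]},\qquad \frac{\Gamma(-\delta_{-0})}{\Gamma(-\delta_{+0})}=e^{-\frac{i\xi t}{2\hbar}}s(t+d)s(t-d).
\]
By \eqref{logs} and Lemma \ref{lem:zeta}, $\zeta$ times the last expression is $ie^{i\theta}=S$. Thus $\tilde c_{\sigma0}=c_{\sigma0}$.
\end{proof}

We record two identities for $J_0$:
\begin{equation}\label{J0}
\partial_tJ_0=\frac{\cE\theta}{2\pi},\qquad e^{J_0(t+2\pi iN)-J_0(t)}=\frac{e^{iN\theta}\,\tilde m^{N^2/4}}{\ell_N(T,g)} .
\end{equation}
The first follows from $\partial_t(\cE-1)=\cE\partial_t$, $\cE T=0$ and $\cE g=-g$. For the second, direct substitution shows that $J_0(t+2\pi iN)-J_0(t)-iN\theta$ equals
\[
\frac{N^2}4\log\tilde m-\frac{N^2T}2-\frac{ig(N^3-N)}6-\sum_{n\ge1}\frac{e^{-iNng}-1+iN\sin ng}{2n\sin^2(ng/2)}e^{-nT}.
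\]
By \eqref{fejer}, the last three terms add up to $-\log\ell_N(T,g)$.

\subsection{Cancellation of the poles}
Let $t$ be large and real, so that $|S|$ is close to $1$. We look for a matrix $M$ whose rows $\va,\vb$ satisfy
\begin{equation}\label{M}
\va(x)=(1,0)+\sum_\alpha\frac{b_\alpha\,\vb(-\delta_\alpha)}{e^{y+y_\alpha}-1},\qquad \vb(x)=(0,1)-\sum_\alpha\frac{b_\alpha\,\va(\delta_\alpha)}{e^{y-y_\alpha}-1}.
\end{equation}
This is a linear system for the values $\va(\delta_\alpha)$ and $\vb(-\delta_\alpha)$. It is a contraction in the supremum norm with weight $(1+k)^{-\tau}$, also for complex $t$ near the given value. So $M$ exists, is $i\hbar$-periodic, has entries in $\cB$, and satisfies
\begin{equation}\label{Mres}
\Res_{-\delta_\alpha}\va=c_\alpha\vb(-\delta_\alpha),\qquad \Res_{\delta_\alpha}\vb=-c_\alpha\va(\delta_\alpha).
\end{equation}
By Lemma \ref{lem:borel} and Liouville's theorem, $\det M=1$.

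\begin{proposition}\label{prop:series}
For large real $t$, the components of $f=u_+\va+u_-\vb$ lie in $\cN_{\kappa(t)}$ and have Casoratian $1$. Moreover,
\[
\Psi(x,t)=e^{J_0(t)}\,\cT\,e^{\pi x/\hbar}f_-(x,\kappa(t)).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:norming}, its reflection, and \eqref{Mres}, all polar parts of $f$ cancel. So $f$ is entire. It solves \eqref{flip} because $M$ is periodic, and \eqref{G4} gives \eqref{bound}. The Casoratian is $\{u_+,u_-\}\det M=1$.

For a finite index set, Lemma \ref{lem:res} shows that $(\Theta_1(-y),\Theta_0(y))/\cT$ solves the second column of \eqref{M}. Here $\cT\neq0$ because $K$ is small. Letting the index set increase to $I$, we conclude that this is the second column of $M$. Comparing asymptotics at $+\infty$ gives
\begin{equation}\label{fminus}
\cT f_-=\varpi\,\Gamma(-x)v(-x)\,\Theta_0(y)+\varpi\,\Gamma(x)v(x)\,\Theta_1(-y).
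\end{equation}

Write $\varphi(x,t)=\Phi(x-a)\Phi(x+a)$ and $t_N=t+2\pi iN$. By \eqref{G2}, the factor \eqref{vac} equals $\varphi(x-i\pi\nu,t_N)/\varphi(x,t)$. Also, $(-1)^{(N-\nu)/2}S^N=i^\nu e^{iN\theta}$. Lemma \ref{lem:part} and \eqref{J0} therefore give
\begin{multline}\label{sheets}
e^{J_0(t)}\varphi(x,t)\Theta_\nu(y)\\
=(i\tilde m^{1/4})^\nu\sum_{N\equiv\nu}e^{J_0(t_N)}\varphi(x-i\pi\nu,t_N)\,\Zop\big(y-\tfrac{i\nu g}2,T+iNg,\tilde m;g\big).
\end{multline}
Multiply \eqref{fminus} by $e^{J_0+\pi x/\hbar}$. Insert \eqref{G3} and \eqref{sheets}, and use the invariance of $v$ noted after Lemma \ref{lem:v}. The first term becomes the even sum in \eqref{Psi}. The second becomes the odd sum with its prefactor, because
\[
i\tilde m^{1/4}e^{\pi x/\hbar}\chi_-(-x)=e^{\frac{i\pi^2}{2\hbar}+\frac{\pi x}\hbar}\cdot e^{\pi(-x-i\pi)/\hbar}\chi_-(-x-i\pi).\qedhere
\]
\end{proof}

\section{Normalization of the series}\label{sec:norm}

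In this section, we show that the factor $e^{J_0}\cT$ in Proposition \ref{prop:series} is proportional to $\Xi$, which completes the proof. Let $t$ be large and real, and set
\[
\omega=u_+'u_--u_+u_-',\qquad U=\begin{pmatrix}u_+(x)&u_-(x)\\ \lambda u_+(x+i\hbar)&\lambda u_-(x+i\hbar)\end{pmatrix},\qquad X=U^{-1}\dot U .
\]
We have $\det U=1$. As in \cite[Section 8]{PW}, we differentiate the equation in the spectral parameter. This gives
\begin{equation}\label{X}
X(x)-X(x-i\hbar)=\dot\kappa\begin{pmatrix}-u_+u_-&-u_-^2\\u_+^2&u_+u_-\end{pmatrix}.
\end{equation}
The integral along a path passing below $\Lambda^+$ and above $\Lambda^-$ is defined by
\[
\cI(h)=\frac1{2\pi i}\int_\R h\,dx+\sum_{p\in\Lambda^+,\ \imag p<0}\Res_ph-\sum_{p\in\Lambda^-,\ \imag p>0}\Res_ph .
\]
With $v_\pm=v(\pm x)$ and $r=\Gamma(x)/\Gamma(-x)$, we have
\begin{equation}\label{omega}
\omega=\frac{v_+'v_--v_+v_-'+v_+v_-\,r'/r}{v(+\infty)P}.
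\end{equation}
At the points that occur in $\cI$, one has $|k|\le C|j|$. The residues of $v_\pm$ there are exponentially small in $|j|$, and the other factors grow polynomially. So $\cI(\omega)$ converges absolutely. The convergence is uniform when the variable $m$ in $v$ ranges over $|m|\le2e^\xi$, so $\cI(\omega)$ may be computed order by order in $m$.

\begin{lemma}\label{lem:first}
We have $\partial_a\log\Xi(\kappa(t))=\partial_a\log\cT+\dot\kappa\,\cI(\omega)$.
\end{lemma}

\begin{proof}
Let $\Omega=\tr(XM'M^{-1})$. For $f$ as in Proposition \ref{prop:series}, \eqref{X} gives
\[
\dot\kappa\,f'\wedge f=\dot\kappa\,\omega-\Omega(x)+\Omega(x-i\hbar).
\]
At both ends of the strip $-\hbar\le\imag x\le0$, the matrix $X$ is bounded by \eqref{G4}, and $M'$ decays exponentially. By \eqref{trace} and Lemma \ref{lem:borel},
\begin{equation}\label{step}
\partial_a\log\Xi=\frac{\dot\kappa}{2\pi i}\int_\R\omega\,dx+\sum_{-\hbar<\imag p<0}\Res_p\Omega .
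\end{equation}

We first compute $\mathsf A=\va'\wedge\va=-(M'M^{-1})_{12}$. Let $\mathsf k(x)=\frac\pi\hbar/\sinh\frac{\pi x}\hbar$. Fix $z$ off the two vertical lines, and put
\[
h_1(x)=\mathsf k(x-z)\,\va(x)\wedge\va(z),\qquad h_2(x)=\mathsf k(x-z)\,\vb(x)\wedge\va(z).
\]
Both functions are $i\hbar$-antiperiodic and decay at $\pm\infty$. By \eqref{Mres},
\[
h_1(x)=\sum_\alpha c_\alpha\mathsf k(x+\delta_\alpha)h_2(-\delta_\alpha),\qquad h_2(x)=-\mathsf k(x-z)-\sum_\alpha c_\alpha\mathsf k(x-\delta_\alpha)h_1(\delta_\alpha).
\]
Solving this system and setting $z=x$, we obtain
\begin{equation}\label{A}
\mathsf A(x)=\mathbf k(x)^{\mathsf T}(1-K^2)^{-1}\mathbf k(x),\qquad \mathbf k(x)=\big(\sqrt{c_\alpha}\,\mathsf k(x+\delta_\alpha)\big)_\alpha .
\end{equation}
The rows $\vb(-x),\va(-x)$ also satisfy \eqref{Mres}, with determinant $-1$. The same calculation gives $(M'M^{-1})_{21}=\mathsf A(-x)$.

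Now let $p\in\delta_\alpha+i\hbar\Z$, and put $\mathsf N=1+c_\alpha\mathsf e_{21}/(x-p)$. The Laurent series $\hat U=U\mathsf N^{-1}$ and $\hat M=\mathsf NM$ are regular at $p$ with determinant $1$, and
\[
\Omega=\tr\big((\hat U^{-1}\partial_a\hat U+\dot{\mathsf N})(\hat M'\hat M^{-1}-\mathsf N')\big).
\]
We have $\mathsf e_{21}^2=0$, and conjugation by $\mathsf N$ preserves the $(1,2)$ entry. Thus
\[
\Res_p\Omega=-\mathsf s_\alpha+c_\alpha X_{12}'(p),\qquad \mathsf s_\alpha=\dot c_\alpha\mathsf A(\delta_\alpha)+c_\alpha\dot\delta_\alpha\mathsf A'(\delta_\alpha).
\]
Lemma \ref{lem:norming} gives $\Res_p\omega=-c_\alpha(u_-^2)'(p)$. By \eqref{G1} and \eqref{HL}, $u_-$ and its derivatives at $p-ij\hbar$ tend to $0$ as $j\to+\infty$, and hence so does $X_{12}'$. Summing \eqref{X}, we get
\[
c_\alpha X_{12}'(p)=\dot\kappa\sum_{j\ge0}\Res_{p-ij\hbar}\omega .
\]
For $p\in-\delta_\alpha+i\hbar\Z$, use $\mathsf N=1-c_\alpha\mathsf e_{12}/(x-p)$ and the decay of $u_+$ at $p+ij\hbar$. This gives
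\[
\Res_p\Omega=-\mathsf s_\alpha-c_\alpha X'_{21}(p)=-\mathsf s_\alpha-\dot\kappa\sum_{j\ge1}\Res_{p+ij\hbar}\omega .
\]

Each progression has exactly one point in the strip, so \eqref{step} equals $\dot\kappa\,\cI(\omega)-2\sum_\alpha\mathsf s_\alpha$. The matrix $K$ is symmetric, with columns $\sqrt{c_\alpha}\,\mathbf k(\delta_\alpha)$. By \eqref{A} and \eqref{detK},
\[
-2\sum_\alpha\mathsf s_\alpha=-2\tr\big(K(1-K^2)^{-1}\dot K\big)=\partial_a\log\cT.\qedhere
\]
\end{proof}

The remaining integral is evaluated by a scaling argument, which explains why $\cE$ appears in the grand potential.

\begin{lemma}\label{lem:second}
We have $\dot\kappa\,\cI(\omega)=\partial_aJ_0$.
\end{lemma}

\begin{proof}
We work with formal series in $m$, on which $\cE m^n=n\xi m^n$. Define
\[
\cE_\pm=(x\mp i\pi)\partial_x+\cE,\qquad \omega_\pm=u_-\,\cE_\pm u_+-u_+\,\cE_\pm u_- .
\]
Then $\omega_--\omega_+=2\pi i\,\omega$, and $\omega_\pm$ is given by \eqref{omega} with $\cE_\pm$ in place of $\partial_x$. Each coefficient of $\omega_\pm$ is meromorphic with poles in $\Lambda$ and decays exponentially on horizontal strips. Only finitely many of its poles enter $\cI$.

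By \eqref{G2}, $u_\pm(x+i\pi)=\beta(x)^{\pm1}u_\pm(x-i\pi)$. The function $\beta$ depends only on $y$, $T$ and $\tilde\lambda$, so it is annihilated by $x\partial_x+\cE$. Applying this vector field gives $\omega_+(x+2\pi i)=\omega_-(x)$. Translating the path by $2\pi i$ crosses exactly the points of $\Lambda$ with $k=0$. Therefore
\begin{equation}\label{shift}
2\pi i\,\cI(\omega)=-\sum_{\sigma=\pm}\ \sum_{p\in\delta_{\sigma0}+i\hbar\Z}\Res_p\omega_+ .
\end{equation}

At such a point $p=\delta_{\sigma0}+ij\hbar$ we have $\cE_+(x-p)=x-p$. Both sides of the identity in Lemma \ref{lem:norming} are $e^{-i\xi\delta_{\sigma0}/2\hbar}m^{j/2}$ times a Laurent series in $m$ with coefficients meromorphic in $(a,\hbar)$. The identity holds for every irrational $\hbar/2\pi$, with $c_{\sigma0}$ read as $\tilde c_{\sigma0}$. So $\cE$ may be applied to it, and we obtain
\begin{equation}\label{resplus}
\Res_p\omega_+=(\cE\log c_{\sigma0}-1)\Res_p(u_+u_-).
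\end{equation}

Since $\det U=1$,
\[
X_{11}=\partial_a\log u_+(x)+\lambda u_-(x)u_+(x+i\hbar)\,\partial_a\log\frac{u_+(x)}{u_+(x+i\hbar)} .
\]
By \eqref{G1}, the coefficients of $X_{11}-\partial_a\log\Gamma$ are rational in $e^x$. At each order in $m$, the residue of $X_{11}$ at $\delta_{\sigma0}+ij\hbar$ therefore agrees with that of $\partial_a\log\Gamma$ once $|j|$ is large. The latter residue is $\sigma$ for $j\ge0$ and $0$ for $j<0$. Summing the residues of the $(1,1)$ entry of \eqref{X} gives
\[
\dot\kappa\sum_{p\in\delta_{\sigma0}+i\hbar\Z}\Res_p(u_+u_-)=-\sigma .
\]
Combining this with \eqref{shift}, \eqref{resplus} and $c_{+0}/c_{-0}=e^{2i\theta}$, we get $\dot\kappa\,\cI(\omega)=\cE\theta/\pi$. This equals $\partial_aJ_0$ by \eqref{J0}. Both series converge, so their sums agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
By Lemmas \ref{lem:first} and \ref{lem:second}, there is a constant $A$ such that $\Xi(\kappa(t))=e^{A+J_0(t)}\cT$ for all large real $t$. Proposition \ref{prop:series} and \eqref{psijost} then give $\psi(x,\kappa(t))=e^A\Psi(x,t)$ for these $t$.

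For complex $t$ with large real part, $v$, $\kappa$ and $J_0$ converge by Lemmas \ref{lem:v} and \ref{lem:zeta}. The identity \eqref{sheets} holds term by term for such $t$. By the estimate in Section \ref{sec:discrete}, the sums over $N$ and $Y$ in \eqref{Psi} therefore converge absolutely and locally uniformly. Hence $\Psi$ is holomorphic on the set where $\real t>t_0$ and $\real x\ne\pm\real t/2$. Each of the three components of this set is convex and contains points with $t$ real. The identity extends to all of them by analytic continuation.
\end{proof}

\end{document}
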